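\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{cor*}{Corollary}
\newtheorem*{q}{Question}

\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\saut}{SAut}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\inn}{inn}
\DeclareMathOperator{\wt}{wt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sph}{\mathcal{S}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\p}[1]{\medskip\paragraph{{\bf #1}}}

\begin{document}

\title[Finite presentability of the Torelli group]{Finite presentability of the Torelli group for \boldmath$\out(F_n)$}
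\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\T_n$ be the group of outer automorphisms of $F_n$ that act
trivially on its abelianization.  We prove that $\T_n$ and its preimage
$\mathrm{IA}_n$ in $\aut(F_n)$ are finitely presented for all $n\geq 4$.
The range is optimal, since Krsti\'c and McCool showed that neither
group is finitely presented when $n=3$.
\end{abstract}

\maketitle

\section{Introduction}

The action on the abelianization of the free group
$F_n=\langle x_1,\dots,x_n\rangle$ defines two \emph{Torelli groups}:
\[ \T_n=\ker\bigl(\out(F_n)\to\gl_n(\Z)\bigr),\qquad
   \K_n=\ker\bigl(\aut(F_n)\to\gl_n(\Z)\bigr). \]
The main theorem of Bestvina--Bux--Margalit \cite{bbm} says, for
$n\geq 3$, that $\T_n$ has dimension $2n-4$, that its top homology is
infinitely generated, and that the group itself is finitely generated.
We strengthen the last of these assertions.

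\begin{main}
For $n\geq 4$, the groups $\T_n$ and $\K_n$ are finitely presented.
\end{main}

The group $\T_n$ is trivial for $n\leq 2$, and $\T_3$ is not finitely
presented \cite{km}.  So $\T_n$ is finitely presented if and only if
$n\neq 3$.  The following consequences are immediate.

\begin{cor*}
Let $n\geq4$.  Then $H_2(\T_n,\Z)$ and $H_2(\K_n,\Z)$ are finitely
generated.  Every finitely presented subgroup of $\gl_n(\Z)$ has
finitely presented preimage in $\aut(F_n)$ and in $\out(F_n)$.
\end{cor*}

\p{Historical background}
Magnus proved in 1934 that $\K_n$ is finitely generated \cite{wm}.
The negative result in rank 3 was obtained by Krsti\'c--McCool in 1997
\cite{km}.  For $n\geq4$, neither finite presentability nor finite
generation of $H_2$ was known; see the discussion in \cite{er}.

Two earlier results come closest.  Day--Putman showed that the
relations of $\K_n$ are generated by finitely many under a suitable set
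of substitutions, and deduced that $H_2(\K_n,\Z)$ is finitely generated
as a $\gl_n(\Z)$-module \cite{dp}.  In 2026, Ershov proved finite
presentability for the preimage in $\aut(F_n)$ of the group of matrices
whose first $d$ rows, or first $d$ columns, are those of the identity,
provided that $n\geq d+115$, or that $d=1$ and $n\geq 26$ \cite{er}.
The corollary gives this for all $d$ and all $n\geq4$.  The case of one
row answers \cite[Problem 3]{km}.

\p{Mapping class groups}
Gaifullin recently proved that the Torelli group of a genus $g$ surface
has finitely generated homology in degrees at most $g-2$ \cite{ga}.
He uses Putman's complex of homologous curves, which is highly acyclic
by work of Minahan, to show that transvections act unipotently on
homology.  He then applies bounded generation.  Our first step is
modelled on this idea, and Lemma~\ref{lem:h2} is his argument
transferred to $\K_n$.

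\p{Strategy}
Roughly, we call a subgroup of $\SL_n(\Z)$ \emph{tame} if the orbit of
each relation of $\K_n$ under this subgroup follows from finitely many
relations.  We prove tameness in three steps: for elementary matrices,
using a complex of homologous spheres; for a block $\SL_2(\Z)$, using
Gersten's presentation; and for $\SL_n(\Z)$, using the Tits building.
The last two steps are needed because $\SL_n(\Z)$ does not actually act
on the relations, so that bounded generation is not enough.

We do not settle the finiteness properties between degree 2 and the
top degree.

\begin{q}
Is $\T_n$ of type $F_{2n-5}$ for all $n\geq 3$?
\end{q}

\p{Automorphisms vs. outer automorphisms}
The group $\K_n$ is often written $\mathrm{IA}_n$.  Since $\T_n$ is its
quotient by the finitely generated group of inner automorphisms, it
suffices to treat $\K_n$.  From now on $n\geq4$, $Q=\SL_n(\Z)$, and
$G=\saut(F_n)$ is the preimage of $Q$.  Maps are composed from right to
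left.


\section{Tame subgroups}\label{sec:tame}

In this section we define tameness and reduce the main theorem to three
propositions, whose proofs occupy the rest of the paper.

\subsection{Filtering the relations}
Write $\K_n=\F/R$ with $\F$ free of finite rank.  Choose
$R_1^\circ\subset R_2^\circ\subset\cdots$ with union $R$, each the
normal closure of a finite set.  Let $R_j$ consist of those $r\in R$
whose image in $\F/R_j^\circ$ lies in the $j$th term of the upper
central series.  The $R_j$ are again increasing normal subgroups with
union $R$.  Write $\inn(f)$ for conjugation by $f\in\F$.  As $\K_n$ has
trivial center, we have:
\begin{equation}\label{eq:center}
\text{if $\inn(f)$ is the identity modulo $R_j$, then $f\in R_{j+1}$.}
\end{equation}

An endomorphism of $\F$ \emph{covers} $g\in G$, and also the image of
$g$ in $Q$, if it induces conjugation by $g$ on $\K_n$.  All
endomorphisms of $\F$ below are of this kind.  For each $g\in G$ fix
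$\theta_g$ covering $g$.  For a word $w=g_1\cdots g_\ell$, put
$\theta_w=\theta_{g_1}\cdots\theta_{g_\ell}$.

Write $\alpha\equiv_k\beta$ if $\alpha$ and $\beta$ agree modulo $R_k$,
and $\alpha\sim_k\beta$ if $\alpha\equiv_k\inn(f)\beta$ for some $f$.
These are equivalence relations.  Two endomorphisms covering the same
element of $G$ (of $Q$) are related by $\equiv_k$ (by $\sim_k$) for
some $k$.  For indexed families, the notation $\alpha_i\equiv\beta_i$
or $\alpha_i\sim\beta_i$ means that \emph{a single $k$ works for all
$i$}.  A family $(\alpha_i)$ is \emph{tame} if for each $j$ there is a
$k$ with $\alpha_i(R_j)\subset R_k$ for all $i$.  The following rules
are clear, and they hold for $\equiv$ as well.
\begin{enumerate}
\item[(T1)] If $\alpha\sim_k\beta$, then $\alpha\gamma\sim_k\beta\gamma$,
with the same $k$.
\item[(T2)] If $\alpha_i\sim\beta_i$ and $(\gamma_i)$ is tame, then
$\gamma_i\alpha_i\sim\gamma_i\beta_i$.
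\item[(T3)] Tameness is preserved by $\sim$ and by composing two families.
\end{enumerate}
Since $k$ does not grow in (T1), that rule can be used in inductions of
unbounded length.

\begin{lem}\label{lem:circ}
Finite families are tame.  Let $X\subset G$ be finite and symmetric.
If for each $j$ there is a $k$ with $\theta_w(R_j^\circ)\subset R_k$
for all words $w$ in $X$, then the family $(\theta_w)$ is tame.
\end{lem}

\begin{proof}
If $\alpha(R_j^\circ)\subset R_k$ and $\alpha$ is onto modulo $R_k$,
then $\alpha(R_j)$ maps to the $j$th center of $\F/R_k$, and so
$\alpha(R_j)\subset R_{j+k}$.  This proves the first claim.  For the
second, choose $j$ so that $\theta_x\theta_{x^{-1}}$ is the identity
modulo $R_j^\circ$ for all $x\in X$.  Cancelling from the middle gives
$\theta_w\theta_{w^{-1}}\equiv 1$, so all $\theta_w$ are onto modulo a
single $R_k$.
\end{proof}

\subsection{Lifts}
A \emph{lift} of a finitely generated subgroup $H\leq Q$ is a tame
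family $(\lambda_h)_{h\in H}$ such that $\lambda_h$ covers $h$ and
$\lambda_h\lambda_{h'}\sim\lambda_{hh'}$.  We call $H$ \emph{tame} if it
has a lift.  Finite subgroups are tame, as are conjugates and finitely
generated subgroups of tame subgroups.

\begin{lem}\label{lem:lifts}
Let $H\leq Q$ be generated by the image of a finite symmetric set
$X\subset G$.  Let $w$ range over words in $X$, with value $[w]\in H$.
\begin{enumerate}
\item Suppose that $(\lambda_h)$ is tame, $\lambda_h$ covers $h$, and
$\lambda_h\theta_x\sim\lambda_{h[x]}$ for $x\in X$.  Then
$\theta_w\sim\lambda_{[w]}$, and $\lambda$ is a lift.  In particular,
lifts are unique up to $\sim$.
\item If $H$ is finitely presented and $(\theta_w)$ is tame, then $H$ is
tame.
\item If $H$ and $K$ are tame, $H$ normalizes $K$, and $H\cap K=1$, then
$HK$ is tame.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $k$ with $\lambda_1\sim_k1$ and
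$\lambda_h\theta_x\sim_k\lambda_{h[x]}$ for all $h,x$.  If
$\theta_w\sim_k\lambda_{[w]}$, then
$\theta_{wx}\sim_k\lambda_{[w]}\theta_x\sim_k\lambda_{[wx]}$ by (T1).
The first claim follows by induction, and it implies the others.

(2) Two words with the same value are connected by applications of
finitely many defining relations, among which we count $xx^{-1}=1$.  By
(T1) and (T2), there is one $k$ such that no application changes the
$\sim_k$-class of $\theta_w$.  So we may choose a word for each
$h\in H$.

(3) Put $\lambda_{hu}=\lambda_h\lambda_u$ for $h\in H$ and $u\in K$.  The
hypothesis of (1) is clear for generators of $K$.  For $x\in X$, the
family $\theta_{x^{-1}}\lambda_{[x]u[x]^{-1}}\theta_x$ is a lift of
$K$.  By uniqueness,
$\lambda_u\theta_x\sim\theta_x\lambda_{[x]^{-1}u[x]}$, which gives the
hypothesis for $x$.
\end{proof}

Call a homomorphism $\Gamma\to G$ \emph{admissible} if $\Gamma$ is
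finitely presented and its image in $Q$ is tame.

\begin{lem}\label{lem:admissible}
If $\Gamma\to G$ is admissible, there is a tame family
$(\mu_\gamma)_{\gamma\in\Gamma}$, unique up to $\equiv$, such that
$\mu_\gamma$ covers the image of $\gamma$ in $G$ and
$\mu_\gamma\mu_{\gamma'}\equiv\mu_{\gamma\gamma'}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:lifts}(1), the $\theta_w$ form a tame family as $w$
ranges over words in the generators of $\Gamma$ and their inverses.
Existence and uniqueness now follow from the proofs of parts (2) and
(1), with $\equiv$ in place of $\sim$.
\end{proof}

\subsection{Proof of the main theorem}
The first proposition is proven in Section~\ref{sec:elementary}.

\begin{prop}\label{prop:elementary}
Let $g$ be a Nielsen automorphism $x_i\mapsto x_ix_l$.  For each $j$
there is a $k$ such that $\theta_w(R_j^\circ)\subset R_k^\circ$ for all
words $w$ in $g^{\pm1}$.
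\end{prop}

By Lemmas~\ref{lem:circ} and~\ref{lem:lifts}(2), each elementary matrix
then generates a tame subgroup.  By repeated use of
Lemma~\ref{lem:lifts}(3), so does any set of matrices that are
simultaneously unitriangular for some ordering of the basis.  We call
such a group \emph{unitriangular}.  The next two propositions are proven
in Sections~\ref{sec:block} and~\ref{sec:galleries}.

\begin{prop}\label{prop:block}
The block $\SL_2(\Z)\leq Q$ is tame.
\end{prop}

\begin{prop}\label{prop:all}
The group $Q$ is tame.
\end{prop}

\begin{lem}\label{lem:h2}
The abelian group $H_2(\K_n,\Z)$ is finitely generated.
\end{lem}

\begin{proof}
We first check finite generation over $\Z Q$ (compare \cite{dp}).  As
$G$ is finitely presented, $H_*(\K_n,\Z)$ is the homology of a complex
of free $\Z Q$-modules that are finitely generated in degrees at most 2.
The group $Q$ is of type $FP_\infty$ \cite{bs}, and hence so are the
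modules $H_0$ and $H_1$, which are finitely generated over $\Z$.  Taking
successive kernels, the boundary and cycle modules $B_0,Z_1,B_1,Z_2$ are
of type $FP_\infty$.  So $H_2$ is a finitely generated module.

By Hopf's formula, $H_2\subset R/[R,\F]$, where each $R_k^\circ$ has
finitely generated image.  By Proposition~\ref{prop:elementary}, the
translates of a finitely generated subgroup of $H_2$ by the powers of an
elementary matrix span a finitely generated subgroup.  Carter--Keller
proved that $Q$ is a product of finitely many cyclic groups generated by
elementary matrices \cite{ck}.  The lemma follows.
\end{proof}

\begin{proof}[Proof of the main theorem]
By Proposition~\ref{prop:all}, the identity of $G$ is admissible.  Let
$\mu$ be given by Lemma~\ref{lem:admissible}, and write $[f]\in\K_n$
for the image of $f\in\F$.  For each generator or inverse generator $s$
of $\F$ we have $\mu_g\inn(s)\equiv\mu_{g[s]}$.  Induction with (T1)
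gives $\inn(f)\equiv\mu_{[f]}$.  In particular $\inn(r)\equiv1$ for
$r\in R$, and so $R=R_k$ for some $k$, by \eqref{eq:center}.

By Lemma~\ref{lem:h2}, the group $R/[R,\F]$ is finitely generated.  After
increasing $k$, the subgroup $R/R_k^\circ$ therefore equals its
commutator with $\F/R_k^\circ$.  It also lies in the $k$th center of
this group, so it is trivial.  Thus $R=R_k^\circ$.
\end{proof}


\section{Homologous spheres}\label{sec:spheres}

Let $M$ be the connected sum of $n$ copies of $S^1\times S^2$.  A
\emph{system} is a set of isotopy classes of essential, nonperipheral
spheres with disjoint representatives.  Its \emph{pieces} are the
components obtained by cutting along it, and it is \emph{simple} if they
are simply connected.  The nonempty systems in $M$ are the simplices of
the sphere complex, on which $\out(F_n)$ acts.

We use two standard facts \cite{cv,ha,hv,chkv}.  The systems containing
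$\sigma$ correspond to choices of a possibly empty system in each piece
of $\sigma$.  The poset of simple systems in $M$, or in any piece, is
contractible.

Fix a primitive class $\phi\in H^1(M,\Z)$, and let $\Sph_\phi$ be the
subcomplex spanned by the spheres Poincar\'e dual to $\pm\phi$.  This
section proves:

\begin{prop}\label{prop:spheres}
For $n\geq4$, the complex $\Sph_\phi$ is connected and simply connected.
\end{prop}

We use a weight function, in the manner of Hatcher--Margalit \cite{hm}
and Minahan for homologous curves.  We begin with the links.

\subsection{Reducing systems}
Let $W$ be a piece whose boundary spheres are divided into two sets
$P^+$ and $P^-$ of the same size $p$.  A \emph{region} of a system
$\tau$ in $W$ is a union $X$ of pieces of $\tau$.  Let
$\partial X\subset\tau$ be the set of spheres having $X$ on exactly one
side, and put
\[ \kappa(X)=|\partial X|-|P^+\cap X|+|P^-\cap X|. \]
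Call $X$ \emph{reducing} if $\kappa(X)<0$.  Let $\D(W)$ be the poset of
systems that have a reducing region.

\begin{lem}\label{lem:link}
If $p\geq2$, then $\D(W)$ is nonempty and connected.  If in addition
$p\geq3$ or $\pi_1(W)$ has rank at least 2, it is simply connected.
\end{lem}

\begin{proof}
A \emph{positive sphere} is obtained by tubing together at least two
spheres of $P^+$ along a tree of arcs.  It bounds a reducing region.  Let
$J^+$ be the poset of nonempty systems of positive spheres, and define
$J^-$ likewise using $P^-$.  Since arcs in $W$ can be made disjoint,
taking unions defines a map from the join $J=J^+*J^-$ to $\D(W)$.

If $X$ is reducing, then some component of $X$ is reducing, and so
contains two spheres of $P^+$.  Similarly, some component of $W-X$
contains two spheres of $P^-$.  Hence the positive systems in $X$ and
the negative systems outside $X$ span a connected subjoin
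$J(X)\subset J$.  It maps into the subposet of systems in $\D(W)$
compatible with $\partial X$, which is contracted by
$\tau\subset\tau\cup\partial X\supset\partial X$.  In particular
$\D(W)$ is connected.

We claim that $\pi_1(J)\to\pi_1(\D(W))$ is onto.  For regions of one
system we have
$\kappa(X\cap X')+\kappa(X\cup X')\leq\kappa(X)+\kappa(X')$.  So if $X$
and $X'$ are reducing, then their union or their intersection is too.
Every loop is therefore homotopic to one of the form
\[ \cdots\supset\partial X_i\subset\partial X_i\cup\partial X_{i+1}
   \supset\partial X_{i+1}\subset\cdots \]
with consecutive reducing regions nested.  Choose a positive sphere
$\eta_i$ in the smaller of $X_i$ and $X_{i+1}$, and join $\eta_{i-1}$ to
$\eta_i$ in $J(X_i)$.  The contractions above show that the resulting
loop is homotopic to the given one, proving the claim.

Suppose that $p\geq3$.  Every element of $J^+$ is compatible with a
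sphere given by a single arc.  Two arcs joining different pairs of
boundary spheres give positive spheres that are disjoint, or are both
disjoint from the sphere given by their union.  So $J^+$ is connected,
and $J$ is simply connected.

Suppose that $p=2$ and that $A=\pi_1(W)$ has rank at least 2.  Place the
four boundary spheres in one punctured ball.  Homotopy classes of arcs
between the spheres of $P^+$ are then indexed by $A$, and likewise for
$P^-$.  Homotopic arcs give isotopic spheres, by the light bulb trick.
So $J$ is a complete bipartite graph, and it suffices to contract in
$\D(W)$ each square $(g,g';h,h')$ formed by two positive arcs and two
negative arcs.

Let $\{x,y\}$ be part of a basis of $A$.  A free splitting with $x$ and
$y$ in different factors is realized by a sphere that separates $P^+$
and the positive arcs $1,x$ from $P^-$ and the negative arcs $1,y$.  This
sphere lies in $\D(W)$ and cones off $(1,x;1,y)$.  Sliding one sphere of
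$P^+$ and one of $P^-$ around loops, we contract every square
$(g,gx;h,hy)$.  For fixed $y$, the permitted elements $x$ generate $A$,
since $xy$ is permitted along with $x$.  Concatenating squares, we
contract all $(g,g';h,hy)$, and then all $(g,g';h,h')$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:spheres}}
The first cohomology of the dual graph of a system embeds in that of
$M$.  Let $\C$ be the poset of systems for which the image contains
$\phi$.  It includes all simple systems.  The simple systems containing a
given $\sigma$ form a product of contractible posets, so $\C$ is
contractible by Quillen's fiber lemma.

For $\sigma\in\C$, let $\wt(\sigma)$ be the least $\ell^1$-norm of a real
cocycle on the dual graph that represents $\phi$.  Adding spheres cannot
increase the weight.  Let $c(\sigma)$ be the union of the supports of the
minimizing cocycles.  By convexity, it is the support of one of them.
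Call $\sigma$ \emph{critical} if $c(\sigma)=\sigma$.  The system
$c(\sigma)$ is always critical, and has the same weight as $\sigma$.

Let $\sigma$ be critical, let $z$ be a minimizer of full support, and
orient the edges so that $z>0$.  Near $z$ the norm is an affine function,
so it is constant in the direction of each coboundary.  Thus every vertex
$v$ has the same number $p_v$ of incoming and outgoing edges.  If there
is more than one vertex, we can add a multiple of the coboundary of a
vertex until some edge vanishes.  So $\sigma$ then properly contains a
critical system of the same weight.  For a graph with one vertex, the
cocycle is unique and integral.  It follows that weights are positive
integers, and that $\wt(\sigma)=1$ exactly when $\sigma$ contains a
vertex of $\Sph_\phi$.

Let $\C_w\subset\C$ be the subposet where $\wt\leq w$.  Discarding the
spheres not dual to $\pm\phi$ deformation retracts $\C_1$ onto the poset
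of simplices of $\Sph_\phi$.  It remains to show for $w\geq2$ that
$\C_{w-1}\to\C_w$ is an isomorphism on $\pi_0$ and $\pi_1$.

Applying $c$ to the systems of weight $w$ is an order preserving
deformation retraction of $\C_w$ onto the union of $\C_{w-1}$ and the
critical systems of weight $w$.  Attach these to $\C_{w-1}$ in order of
size.  The link of $\sigma$ is the join $L*U$, where $L$ consists of its
proper critical subsystems of weight $w$, and $U$ consists of the systems
$\tau\supset\sigma$ of smaller weight.

To identify $U$, let $W_v$ be the piece of $\sigma$ at $v$, with $P^+$
its outgoing and $P^-$ its incoming spheres.  Let $\tau_v$ be the part of
$\tau$ in $W_v$, and extend $z$ by zero to $\tau$.  By convexity,
$\tau\in U$ if and only if the norm has negative derivative at $z$ in the
direction of some coboundary $\delta f$.  Here $f$ is a function on the
pieces of $\tau$, and the derivative equals
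\[ \sum_v\int_{\R}\kappa\bigl(W_v\cap\{f>s\}\bigr)\,ds. \]
So $\tau\in U$ if and only if $\tau_v\in\D(W_v)$ for some $v$.
Discarding the other $\tau_v$ shows that $U$ is homotopy equivalent to
the join of the $\D(W_v)$.

Some $p_v$ is at least 2, for otherwise the graph is a circle and $w=1$
by primitivity.  So $U$ is nonempty and connected, by
Lemma~\ref{lem:link}.  If there is more than one vertex, then $L$ is
nonempty.  If there is only one, then either $p_v\geq3$, or $p_v=2$ and
$\pi_1(W_v)$ has rank $n-2\geq2$, and so $U$ is simply connected.  In
every case $L*U$ is simply connected. \qed


\section{Elementary matrices}\label{sec:elementary}

We now prove Proposition~\ref{prop:elementary} using the action on
$\Sph_\phi$.  We first treat the vertex stabilizer.

\subsection{The vertex stabilizer}
Let $A=\langle x_1,\dots,x_{n-1}\rangle$.  Write $\K_{n-1}$ as the direct
limit of surjections $I_1\to I_2\to\cdots$ of finitely presented groups.
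Each $I_j$ acts on $A$.

\begin{lem}\label{lem:toy}
For all large $j$, the group $[A,A]\rtimes I_j$ is finitely presented.
\end{lem}

The relations at issue say that left and right multiplications of $x_n$
commute.  In rank 3 they give the infinitely many tori in the toy model
of \cite{bbm}.

We use the invariant $\Sigma^2$.  A nonzero character $\chi$ of a
finitely presented group $\Gamma$ lies in $\Sigma^2(\Gamma)$ if, for some
finite presentation, the subcomplex of the Cayley complex spanned by
$\{\chi\geq0\}$ is connected and simply connected.  Renz proved that
$\Sigma^2(\Gamma)$ is open, and that a subgroup containing
$[\Gamma,\Gamma]$ is finitely presented if and only if all nonzero
characters vanishing on it lie in $\Sigma^2(\Gamma)$ \cite{re,br}.  The
idea of combining such invariants with the symmetry under an arithmetic
group appears in \cite{eh,cep}.

\begin{proof}
Let $I$ be finitely presented, with a surjection to $\K_{n-1}$.  Extend
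characters of $A$ to $A\rtimes I$ by zero, and let $O(I)$ be the open set
of those in $\Sigma^2(A\rtimes I)$.  We must show that $O(I_j)$ contains
all nonzero characters for large $j$.

\emph{Step 1: the character $\chi_1$ dual to $x_1$ lies in some $O(I_j)$.}
For $I=I_j$ with $j$ large, the inner automorphisms lift to a
homomorphism $D:A\to I$ with $gD(w)g^{-1}=D(gw)$.  The kernel $A_1$ of
$\chi_1$ on $A$ is free on the $x_1^kx_ix_1^{-k}$ with $i\geq2$.  We show
that $A_1\rtimes I$ is finitely presented.

Adjoin generators $\hat x_2,\dots,\hat x_{n-1}$ to $I$.  Define a
homomorphism $e$ on $A_1$ by
$e(x_1^kx_ix_1^{-k})=D(x_1)^k\hat x_iD(x_1)^{-k}$, and put
$\ell_i=\hat x_i^{-1}D(x_i)$.  Since $n\geq4$, the set
$Y_i=\{x_l,\ x_ix_l: 2\leq l\leq n-1,\ l\neq i\}$ generates
$\langle x_2,\dots,x_{n-1}\rangle$.  For $y\in Y_i$ the triple
$x_1,x_i,y$ is part of a basis.  So there is $g_{i,y}\in I$ that fixes
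$x_1$ and $x_i$ and sends $y$ to $x_1yx_1^{-1}$.  Impose the finitely
many relations
\begin{gather*}
g\hat x_ig^{-1}=e(gx_i)\quad\text{for $g$ a generator of $I$},\\
[\ell_i,e(y)]=[\ell_i,g_{i,y}]=1,\qquad
g_{i,y}e(y)g_{i,y}^{-1}=D(x_1)e(y)D(x_1)^{-1}.
\end{gather*}
They hold in $A_1\rtimes I$, with $\hat x_i=x_i$.

As $g_{i,y}$ commutes with $D(x_1)$, conjugating by its powers shows that
$\ell_i$ commutes with every $e(x_1^kyx_1^{-k})$, and so with $e(A_1)$.
Thus $e$ is equivariant for each $D(x_i)$, and hence for $D(A)$.  By the
first relation it is then equivariant for $I$.  So we have presented
$A_1\rtimes I$.

\emph{Step 2: a surjection $I\to I'$ over $\K_{n-1}$ gives
$O(I)\subset O(I')$.}
Its kernel $K$ centralizes $A$ and is normally generated by finitely many
words $r$.  Let $\chi\in O(I)$, with simply connected half-space $Z$.  The
half-space for $A\rtimes I'$ is obtained from $Z/K$, whose fundamental
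group is $K$, by filling the loops labelled by the words $r$.  Take
$a\in A$ with $\chi(a)>0$.  For any $g\in A\rtimes I$ and large $k$, the
$r$-loop at $ga^k$ lies in $Z/K$ and represents
$ga^kra^{-k}g^{-1}=grg^{-1}$.  So all of $K$ is killed.

\emph{Step 3.}  Twist the map $I_j\to\K_{n-1}$ by conjugation by an
element of $\aut(A)$.  This translates $O(I_j)$ by the corresponding
matrix.  The twisted map factors through a surjection onto some $I_{j'}$.
By Step 2, the increasing union $\bigcup O(I_j)$ is therefore invariant
under $\gl_{n-1}(\Z)$.  Any ray of characters can be moved arbitrarily
close to that of $\chi_1$ by a permutation and a power of an elementary
matrix.  So the $O(I_j)$ cover the sphere of rays, and compactness
finishes the proof.
\end{proof}

\subsection{Assembling the stabilizers}
By symmetry we may take $g$ to be $x_n\mapsto x_nx_1$.  Let
$H=\K_n\rtimes\langle g\rangle$, let $\chi:H\to\Z$ be the projection, and
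let $\phi$ be dual to $x_n$.  Then $H$ acts on $\Sph_\phi$.

\begin{lem}\label{lem:stab}
The group $\K_n$ is transitive on the vertices of $\Sph_\phi$.  A vertex
stabilizer in $H$ is $V=F_n\rtimes(A'\rtimes\K_{n-1})$, where
$A'=[A,A]\langle x_1\rangle$.  The stabilizer in $H$ of any simplex fixes
it pointwise, and $\chi$ maps this stabilizer onto $\Z$ with finitely
generated kernel.
\end{lem}

\begin{proof}
The dual graph of a simplex is a circle.  Its vertex groups $A_i$ are
nontrivial, and $\ker\phi=\bigoplus H_1(A_i)$.  The subgroup of
$\out(F_n)$ fixing each of its spheres with coorientation is the image of
$\prod(A_i\rtimes\aut(A_i))$; see \cite{hv,chkv}.  An element
$(a_i,f_i)_i$ acts on $\ker\phi$ through the $f_i$, and adds $\sum[a_i]$
to the class of a loop crossing each sphere once.

For a single sphere, $(a,f)$ acts as $f$ on $A$ and sends $x_n$ to
$x_na$.  This gives $V$, where $F_n$ is the group of inner automorphisms.
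It also shows that the stabilizer of the sphere realizes every matrix
fixing $\phi$.  As $\out(F_n)$ is transitive on cooriented nonseparating
spheres, the first claim follows.

Since $H$ acts trivially on $\ker\phi$, it cannot permute the pieces of a
simplex nontrivially.  Writing $[x_1]=\sum[a_i]$ gives an element of the
stabilizer with $\chi=1$.  Modulo inner automorphisms, the kernel of
$\chi$ on the stabilizer is a quotient of
$\prod([A_i,A_i]\rtimes\K_{r_i})$, where $r_i$ is the rank of $A_i$.  This
is finitely generated, because $\K_{r_i}$ is finitely generated and
contains the inner automorphisms of $A_i$.
\end{proof}

\begin{lem}\label{lem:limit}
The group $H$ is a direct limit of groups in which the kernel of $\chi$
is finitely presented.
\end{lem}

\begin{proof}
We use the usual presentation of a group acting on a simply connected
complex \cite{kb}.  Let $\tilde H$ be the group of all lifts of elements
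of $H$ to the universal covering tree of the 1-skeleton of $\Sph_\phi$.
It is an HNN extension of $V$ with one stable letter $g_e$ for each orbit
of edges, and we may take $\chi(g_e)=0$.  By
Proposition~\ref{prop:spheres}, $H$ is the quotient of $\tilde H$ by one
deck transformation $r_\Delta$ for each orbit of triangles $\Delta$.  It
translates along a line covering $\partial\Delta$.  By
Lemma~\ref{lem:stab}, some $t_\Delta\in\tilde H$ with $\chi(t_\Delta)=1$
fixes this line pointwise, and so commutes with $r_\Delta$.

The group $V$ is the limit of the $V_j=F_n\rtimes(A'\rtimes I_j)$.  By
Lemma~\ref{lem:toy}, the kernel $V_j^0$ of $\chi$ on $V_j$ is finitely
presented for large $j$.  In each edge stabilizer choose $t_e$ with
$\chi(t_e)=1$, and finitely many generators $x$ for the kernel of $\chi$.
Let $B_e$ have these generators, and relations expressing each
$t_e^{\pm1}xt_e^{\mp1}$ as a word in the $x$'s.  Then $B_e$ is finitely
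presented, and the kernel $B_e^0$ of $\chi$ on it is finitely generated.

Take finitely many edges $e$, and $j$ so large that the two maps
$B_e\to V$ lift to maps $\iota_0,\iota_1:B_e\to V_j$.  Let $\tilde H'$ be
generated by $V_j$ and these $g_e$, with relators
$r_x=g_e\iota_0(x)g_e^{-1}\iota_1(x)^{-1}$ for $x\in B_e$.  Then
$\tilde H$ is the direct limit of such groups.  If we impose only the
$r_{t_e}$, the kernel of $\chi$ is the free product of $V_j^0$ and the
free group on the $g_e$.  The set $\{r_x:x\in B_e^0\}$ is then invariant
under conjugation by $\iota_1(t_e)$.  So its normal closure may be taken
inside this kernel, where it is finitely normally generated.  Thus
$\ker\chi$ is finitely presented in $\tilde H'$.

Given finitely many triangles, each pair $r_\Delta,t_\Delta$ lifts to a
commuting pair in a large enough $\tilde H'$.  Killing $r_\Delta$ then
adds just one relation to $\ker\chi$.  The resulting groups have direct
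limit $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:elementary}]
Adjoin a letter $t$ to $\F/R_j^\circ$, with relations
$t^{\pm1}st^{\mp1}=\theta_{g^{\pm1}}(s)$ for the generators $s$ of $\F$.
This finitely presented group maps to $H$.  By Lemma~\ref{lem:limit}, the
map factors through a group in which the kernel $N$ of $\chi$ is finitely
presented.  The induced map $\F\to N$ kills every $\theta_w(R_j^\circ)$.
For large $k$, the map $N\to\K_n$ lifts to $\F/R_k^\circ$.  After
increasing $k$, the composite $\F\to N\to\F/R_k^\circ$ is the quotient
map.  So $\theta_w(R_j^\circ)\subset R_k^\circ$.
\end{proof}


\section{The rank two block}\label{sec:block}

In this section we prove Proposition~\ref{prop:block}.  We describe $G$
by relations that each lie in an admissible group preserved by the block.
Two computations are deferred to the appendix.

\subsection{Generators and relations}
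A \emph{letter} is an element $x_i^{\pm1}$, and a bar denotes inversion.
For a letter $p$ and a word $w$ not involving $p^{\pm1}$, let $E_p(w)$
send $p$ to $pw$ and fix the other basis elements.  Put
$C_p(w)=E_p(w)E_{\bar p}(w)$, which sends $p$ to $\bar wpw$.  Both are
homomorphisms in $w$.  When these symbols are given in another group for
letters $w$, we extend them multiplicatively.

Put $a=x_1$ and $b=x_2$.  Call the letters $a^{\pm1},b^{\pm1}$
\emph{low}, and the others \emph{high}.  There are at least two high basis
elements.

\begin{lem}\label{lem:presentation}
Suppose that a group $\G$ contains elements $E_p(q)$, for letters
$q\neq p^{\pm1}$ that are not both low, with $E_p(\bar q)=E_p(q)^{-1}$.
Assume the following for all low $c,c'$ and high $u,u'$.
\begin{enumerate}
\item[(K0)] The elements with $p$ and $q$ high satisfy all the relations
that they satisfy in $G$.
\item[(K1)] $E_u(w)$ commutes with $E_{\bar u}(w')$, and
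$gE_u(w)g^{-1}=E_u(gw)$ for each given element $g=E_q(r)$ with
$q,r\neq u^{\pm1}$.
\item[(K2)] $E_c(u)$ commutes with $E_{c'}(u')$ if $c\neq c'$, and
$E_u(u')E_c(u)E_u(u')^{-1}=E_c(uu')$ if $u'\neq u^{\pm1}$.
\item[(K3)] $C_u(c)E_c(\bar u)C_u(c)^{-1}=E_{\bar c}(u)$.
\end{enumerate}
Then there is a homomorphism $G\to\G$ taking each of these automorphisms
to the element with the same name.
\end{lem}

Let $X$ be the set of the eight automorphisms $E_c(d)$ with $c$ and $d$
low.  For a high basis element $u$, let $\Phi_u$ be the free group on
$C_u(a)$, $C_u(b)$, and the four symbols $E_c(u)$.  It maps to $G$.  For
$x\in X$ we lift conjugation by $x$ to an endomorphism $\psi_x$ of
$\Phi_u$.  Set $\psi_xC_u(w)=C_u(xw)$.  For $x=E_a(b)$, set
$\psi_xE_c(u)=E_c'(u)$, where
\begin{align*}
E'_a(u)&=C_u(\bar b)E_a(u)C_u(b), & E'_{\bar a}(u)&=E_{\bar a}(u),\\
E'_b(u)&=E'_a(u)^{-1}E_b(u), & E'_{\bar b}(u)&=E_a(u)E_{\bar b}(u).
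\end{align*}
The other $\psi_x$ are obtained by applying the signed permutations of
$a,b$, which act simply transitively on $X$.

For distinct high basis elements $y,z$, let $\Gamma_{yz}$ be generated by
$\Phi_y$, $\Phi_z$, and
$\Omega=\{E_y(z),E_{\bar y}(z),C_y(z),C_z(y)\}$, subject to the relations
below.  Here $\{u,v\}=\{y,z\}$, the letters $c,c'$ are low, and
$\omega\in\Omega$.
\begin{enumerate}
\item[(R1)] $gC_u(p)g^{-1}=C_u(gp)$ for generators $g$ of $\Phi_v$ and
$p\in\{a,b,v\}$.
\item[(R2)] $\omega$ commutes with $C_y(c)C_z(c)$.
\item[(R3)] $E_c(u)$ commutes with $E_{c'}(v)$ for $c\neq c'$.
\item[(R4)] $\omega E_c(u)\omega^{-1}=E_c(\omega u)$.
\item[(R5)] $C_z(c)E_c(\bar z)C_z(c)^{-1}=E_{\bar c}(z)$.
\end{enumerate}
These hold in $G$, and the image of $\Gamma_{yz}$ in $Q$ is
unitriangular.  So $\Gamma_{yz}\to G$ is admissible.  Conjugating (R3) by
$E_y(z)$ shows that, in $\Gamma_{yz}$,
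\begin{equation}\label{eq:same}
[E_c(z),E_{c'}(z)]=1\quad\text{for }c\neq c'.
\end{equation}

\begin{lem}\label{lem:invariance}
For $x\in X$, the maps $\psi_x$ on $\Phi_y$ and $\Phi_z$ extend to an
endomorphism of $\Gamma_{yz}$ fixing $\Omega$.
\end{lem}

\subsection{Proof of Proposition~\ref{prop:block}}
Let $I$ be the set of words in $X$.  For $m\in I$, let $\psi_m$ be the
corresponding composite of the $\psi_x$.  The $\equiv$-classes of tame
families indexed by $I$ form a monoid.  Let $\G$ be its group of units.
The \emph{inner} classes $(\inn(f_m))_m$ form a normal subgroup.  By
Lemma~\ref{lem:admissible}, each admissible $\Gamma$ gives a homomorphism
\[ \Gamma^I\to\G,\qquad(\gamma_m)_m\mapsto(\mu_{\gamma_m})_m. \]
By uniqueness, these are compatible with homomorphisms
$\Gamma'\to\Gamma$ over $G$.

We construct $\rho:G\to\G$ such that the $m$th term of $\rho(g)$ covers
$mgm^{-1}$.  For a high letter $u$, let $A_u$ be the free group on the
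basis elements other than $u^{\pm1}$.  Then $E_u:A_u\to G$ is admissible.
Let $\rho(E_u(p))$ be the image of $(m(p))_m\in A_u^I$.  For a low letter
$c$ and a high basis element $u$, let $\rho(E_c(u))$ be the image of
$(\psi_mE_c(u))_m\in\Phi_u^I$.  Note that
$\rho(E_u(c))\rho(E_{\bar u}(c))$ is the image of $(\psi_mC_u(c))_m$.
This follows from compatibility for the maps from $\langle a,b\rangle$ to
$\Phi_u$ and to $A_u\times A_u$.

We check the hypotheses of Lemma~\ref{lem:presentation}.  The families in
(K0) are constant, so (K0) holds.  Each instance of (K1) holds term by
term in a group $(A_u\times A_u)\rtimes\Psi$.  Here $\Psi$ is $\Phi_v$ if
$g=E_c(v^{\pm1})$.  If $g=E_q(r)$ with $q$ high, it is the free group of
all $E_q(w)$ with $w$ not involving $u^{\pm1}$.  These semidirect products
are finitely presented with unitriangular image, hence admissible.
Finally, each instance of (K2) or (K3) holds in some $\Gamma_{yz}$, by
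(R3)--(R5) and \eqref{eq:same}.  By Lemma~\ref{lem:invariance}, so does
its image under every $\psi_m$.  It therefore holds in $\Gamma_{yz}^I$,
and so in $\G$.  Thus $\rho$ exists.

For $x\in X$, the definitions give
\begin{equation}\label{eq:shift}
\rho(g)_{mx}\equiv\rho(xgx^{-1})_m
\end{equation}
for the generators $g$ above.  Both sides are homomorphisms to $\G$, so
this holds for each $g\in G$.

By Magnus \cite{wm}, $\K_n$ is the normal closure in $G$ of $C_y(z)$, for
high basis elements $y\neq z$.  The class $\rho(C_y(z))$ is constant and
inner, so $\rho(\K_n)$ consists of inner classes.  For each generator $s$
of $\F$, write $\rho(s)=(\inn(\alpha_m(s)))_m$.  This defines
endomorphisms $\alpha_m$ of $\F$ covering $m$.

For each $r\in R$ we have $\inn(\alpha_m(r))\equiv1$.  By
\eqref{eq:center}, for each $j$ there is thus a $k$ with
$\alpha_m(R_j^\circ)\subset R_k$ for all $m$.  Similarly,
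\eqref{eq:shift} for $g=s$ and \eqref{eq:center} give
$\alpha_{mx}\equiv\alpha_m\theta_x$.  Induction with (T1) yields
$\theta_m\equiv\alpha_m$.  So $(\theta_m)$ is tame by
Lemma~\ref{lem:circ}, and Lemma~\ref{lem:lifts}(2) applies. \qed


\section{Galleries}\label{sec:galleries}

We now prove Proposition~\ref{prop:all}.  The group $Q$ is transitive on
the chambers of the Tits building of complete flags in $\Q^n$.  Let
$P_i\leq Q$ be the stabilizer of the standard flag with its $i$th
subspace omitted.  It is built by semidirect products from a
unitriangular group, a block $\SL_2(\Z)$, and a finite diagonal group.  By
Lemma~\ref{lem:lifts}(3) it is tame, and so is $\langle P_i,P_j\rangle$
for $|i-j|\geq2$.  The lifts of these groups agree up to $\sim$ on their
intersections, so we denote them all by $\lambda$.

A \emph{path} is a sequence $\gamma=(g_0,\dots,g_\ell)$ in $Q$ with each
$p_s=g_{s-1}^{-1}g_s$ in some $P_i$.  It determines a gallery.  Put
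\[ \Lambda(\gamma)=\lambda_{p_1}\cdots\lambda_{p_\ell}. \]
\emph{In this section, equivalences are uniform over all paths whose
length is below any given bound.}  For such paths, the $\Lambda(\gamma)$
form a tame family.  They are invariant under left translation, and
reversal gives an inverse up to $\sim$.  Up to $\sim$, we may also replace
a subpath lying in a coset of one of the tame groups above by another
such subpath with the same ends.  In particular, $\Lambda(\gamma)$ depends
only on the ends of $\gamma$ and on its gallery.

\subsection{Hexagons}
Consider a block $\SL_3(\Z)$ on three consecutive coordinates.  The next
argument imitates the proof that $K_2$ is central in the Steinberg group.

\begin{lem}\label{lem:central}
If $\gamma$ and $\delta$ are paths in $\SL_3(\Z)$ and $\gamma$ is closed,
then $\Lambda(\gamma)\Lambda(\delta)\sim\Lambda(\delta)\Lambda(\gamma)$.
\end{lem}

\begin{proof}
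Choose a fourth coordinate, and let $U\cong\Z^3$ be the corresponding row
or column group.  Each $P_i\cap\SL_3(\Z)$ normalizes $U$, so their product
is tame.  Hence $\lambda_p\lambda_u\sim\lambda_{pup^{-1}}\lambda_p$ for
$u\in U$ and each step $p$ of $\gamma$.  As $\gamma$ is closed,
$\Lambda(\gamma)$ commutes with $\lambda_u$ up to $\sim$.

The row and column groups generate $\SL_4(\Z)$.  So
$\Lambda(\gamma)\theta_x\sim\theta_x\Lambda(\gamma)$ for each fixed
$x\in G$ lying over $\SL_3(\Z)$.  Let $w$ be a word in finitely many such
$x$ whose images generate $P_i\cap\SL_3(\Z)$.  Move $\Lambda(\gamma)$
through $\theta_w$ one letter at a time.  The prefixes of the $\theta_w$
form a tame family, so one $k$ serves for all moves.  Thus
$\Lambda(\gamma)\lambda_p\sim\lambda_p\Lambda(\gamma)$ for each step $p$
of $\delta$.
\end{proof}

The building of $\SL_3$ is the incidence graph of lines and planes in
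$\Q^3$.  A loop $c$ in this graph lifts to a closed path in $\SL_3(\Z)$.
Let $z(c)$ be the value of $\Lambda$ on a chosen lift.  Homotopic loops of
bounded length differ by a change of base point and boundedly many
backtracks.  So by Lemma~\ref{lem:central}, up to $\sim$, the function $z$
is multiplicative and is invariant under free homotopy and under
$\SL_3(\Z)$.

Three pairwise independent primitive vectors give a loop through their
three lines and the planes that they span in pairs.  Write
$z[v_1,v_2,v_3]$ for its value.  The induction in the next proof is that of
Ash--Rudolph \cite{ar}.

\begin{lem}\label{lem:hexagon}
We have $z[v_1,v_2,v_3]\sim1$, uniformly in the $v_i$.
\end{lem}

\begin{proof}
Let $d=|\det(v_1,v_2,v_3)|$.  If $d=0$, the loop is null-homotopic.  If
$d=1$, it is a translate of one fixed loop.  Also, four vectors define a
map from a subdivided complete graph to the building, and one triangle of
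this graph is a product of conjugates of the other three.  So there is a
single $k$ such that $z[v_1,v_2,v_3]\sim_k1$ whenever $d\leq1$, and such
that always
\[ z[v_1,v_2,v_3]\sim_k z[v,v_2,v_3]\,z[v_1,v,v_3]\,z[v_1,v_2,v]. \]
If $d>1$, there is a primitive integral vector $v=\sum t_iv_i$ with
$0\leq t_i<1$.  It is parallel to no $v_i$, and the three triples on the
right have smaller $d$.  By induction, each factor is $\sim_k1$.  Removing
the factors from left to right with (T1) shows that their product is
$\sim_k1$, with the same $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:all}}
We claim that $\Lambda(\gamma)\sim1$ for closed paths of bounded length.
A nonempty gallery of reduced type is never closed.  By Tits's solution of
the word problem in Coxeter groups, a type that is not reduced can be
changed by braid moves until two consecutive letters agree \cite{ab}.  The
gallery can then be shortened inside a coset of some $P_i$.  So a bounded
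number of braid moves and shortenings makes $\gamma$ trivial.

Each braid move takes place in a residue of type $\{i,j\}$.  It preserves
$\Lambda$ up to $\sim$, by tameness of $\langle P_i,P_j\rangle$ if
$|i-j|\geq2$, and by Lemma~\ref{lem:hexagon} otherwise.  This proves the
claim.

The building has finite diameter.  For each $q\in Q$, choose a path
$\gamma_q$ of bounded length from $1$ to $q$.  The family
$\Lambda(\gamma_q)$ is tame, and by the claim
$\Lambda(\gamma_q)\Lambda(\gamma_{q'})\sim\Lambda(\gamma_{qq'})$.  It is
therefore a lift of $Q$. \qed


\appendix
\section*{Appendix: Proofs of Lemmas~\ref{lem:presentation}
and~\ref{lem:invariance}}

We keep the notation of Section~\ref{sec:block}.  By Gersten \cite{ge},
the group $G$ is generated by the $E_p(q)$, and the following relations
suffice.
\begin{enumerate}
\item[(G1)] $E_p(\bar q)=E_p(q)^{-1}$.
\item[(G2)] $E_p(q)$ commutes with $E_{\bar p}(q')$.
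\item[(G3)] $gE_p(s)g^{-1}=E_p(gs)$ for $g=E_q(r)$ with
$q,r\neq p^{\pm1}$.
\item[(G4)] All relations of $G$ among the eight generators that involve
two given basis elements.
\end{enumerate}
Of the relations (G4), Gersten needs only two kinds.

\begin{proof}[Proof of Lemma~\ref{lem:presentation}]
\emph{The missing generators.}  For low letters $d\neq c^{\pm1}$ and a
high letter $y$, define $e_y$ by
\[ E_y(d)E_c(y)E_y(d)^{-1}=E_c(y)\,e_y. \]
Let $z\neq y^{\pm1}$ be high.  By (K1) we have
$E_z(y)E_z(d)=E_y(d)E_z(y)E_y(d)^{-1}$, and $E_y(d)$ commutes with
$E_c(z)$.  Conjugating $E_c(z)$ by both sides and using (K2), we get
\[ E_c(zy)\,E_z(y)e_zE_z(y)^{-1}=E_c(zy)\,e_y. \]
By (K1), $e_y$ commutes with $E_z(y)$.  So $e_y=e_z$, and we call this
common element $E_c(d)$.

\emph{Relations (G1)--(G3).}  For $p$ high, (G2) and (G3) follow from
(K1), since $E_c(d)$ can be written using a letter $y\neq p^{\pm1}$.  In
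particular $E_y(d)$ commutes with $E_c(\bar d)$.  Conjugating $E_c(y)$ by
$E_y(d)E_y(\bar d)=1$ then gives $E_c(d)E_c(\bar d)=1$, which is (G1).

Now let $p=c$ be low.  For $u$ high, $E_{\bar c}(u)$ commutes with
$E_c(y)$ and $E_y(d)$ when $y\neq u^{\pm1}$, and hence with $E_c(d)$.  So
$E_c(d)$ also commutes with $E_{\bar c}(d')$, a word in $E_{\bar c}(y)$
and $E_y(d')$.  Together with (K2), this gives (G2).

For (G3) we may assume $s\neq\bar q$.  Suppose that $q$ is high.  If
$s\neq q$, the relation is a commutation already proven.  If $s=q$, it is
(K2) or the definition of $E_c(r)$.  Otherwise $q=d$ is low and $r=u$ is
high.  For $s$ high the relation is (K2).  For $s=d$, take
$y\neq u^{\pm1}$ and compute
\begin{align*}
E_d(u)E_c(d)E_d(u)^{-1}&=E_c(\bar y)E_y(du)E_c(y)E_y(du)^{-1}\\
&=E_c(\bar y)E_y(d)E_c(yu)E_y(d)^{-1}=E_c(du).
\end{align*}

\emph{Relations (G4).}  Let $p,q,z$ be letters from three different basis
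elements, with $z$ high.  In $G$, the word
$w_{pq}=E_{\bar p}(q)E_q(p)E_p(\bar q)$ is the signed permutation $\sigma$
with $p\mapsto\bar q$ and $q\mapsto p$.  We claim that in $\G$ it
conjugates each $E_s(s')$ to $E_{\sigma s}(\sigma s')$.

By (G3), this holds for $s=z^{\pm1}$, and for $E_s(z)$ with
$s\neq p^{\pm1},q^{\pm1}$.  Also by (G3),
\[ E_p(\bar q)E_q(z)E_p(q)=E_p(z)E_q(z)=E_q(z)E_p(z)
   =E_q(\bar p)E_p(z)E_q(p). \]
With (G2), this shows that $w_{pq}$ conjugates $E_q(z)$ to $E_p(z)$.  As
$w_{pq}^{-1}=w_{\bar pq}$, it also conjugates $E_{\bar p}(z)$ to $E_q(z)$.
The cases $E_{\bar q}(z)$ and $E_p(z)$ follow from the identity
$E_{\bar s}(z)=C_z(s)E_s(\bar z)C_z(s)^{-1}$, which is (K3) or (K0).
Finally, the generators not involving $z$ are
$E_s(s')=E_s(\bar z)E_z(s')E_s(z)E_z(s')^{-1}$.  This proves the claim.

These $\sigma$ generate all permutations of the basis up to sign.  So
every relation in (G4) is conjugate in $\G$ to a relation of $G$ on two
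high basis elements, which holds by (K0).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invariance}]
The presentation is invariant under signed permutations of $a,b$, so we
take $x=E_a(b)$.  Relation (R1) extends to all $g\in\Phi_v$ and all words
in $a,b,v$, and so it is preserved.  It implies that $C_y(w)$ and
$C_z(w')$ commute for $w,w'\in\langle a,b\rangle$.  Thus
$D(w)=C_y(w)C_z(w)$ is a homomorphism, and (R2) is preserved.  By (R1),
$E_a'(u)=D(\bar b)E_a(u)D(b)$.  So (R4) holds for $E'_a$, as it does for
$E'_{\bar a}$.

\emph{Relation (R3).}  By (R1) and (R3), $E_{\bar a}(v)$ commutes with
$E'_a(u)$.  Using (R4) as well, we find
\begin{align*}
E_b(v)E'_a(u)E_b(v)^{-1}&=C_u(\bar v)E'_a(u)C_u(v)
   =E'_a(v)E'_a(u)E'_a(v)^{-1},\\
E_{\bar b}(v)E'_a(u)E_{\bar b}(v)^{-1}&=C_u(\bar b)E_a(\bar vuv)C_u(b)
   =E_a(v)^{-1}E'_a(u)E_a(v).
\end{align*}
So $E'_a(u)$ commutes with $E'_{\bar a}(v)$, $E'_b(v)$, and
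$E'_{\bar b}(v)$.  The pairs $(\bar a,b)$, $(\bar a,\bar b)$, and
$(b,\bar b)$ follow from this, the definitions, and (R3).

\emph{Relation (R4) for $E'_b$ and $E'_{\bar b}$.}  Let $(f,g,h)$ be
$(E'_a,E'_b,E_b)$ or $(E_a,E_{\bar b},E'_{\bar b})$, viewed as
homomorphisms on $\langle y,z\rangle$.  In both cases $h(u)=f(u)g(u)$, and
$g(v)$ commutes with $f(u)$.  Relation (R4) is known for $f$ and for one of
$g,h$.  So any $\omega$ that fixes $v$ commutes with $g(v)$.  Conjugating
by $E_y(z)$ and by $C_z(y)$ shows that $g(z)$ commutes with $f(z)$, and
that $g(y)$ commutes with $f(\bar yzy)$.  It follows that $h(w)=f(w)g(w)$
for $w=yz$, $\bar zy$, $\bar zyz$, and $\bar yzy$.  Together with $y$ and
$z$, these are all the words $\omega u$.  So (R4) for $g$ is equivalent to
(R4) for $h$, and both hold.

\emph{Relation (R5).}  The relations for $c$ and $\bar c$ are equivalent.
For $c=a$ and $c=b$ we have
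\begin{align*}
C_z(ab)E'_a(z)^{-1}C_z(ab)^{-1}&=C_z(a)E_a(\bar z)C_z(a)^{-1}
   =E'_{\bar a}(z),\\
C_z(b)E'_b(z)^{-1}C_z(b)^{-1}&=E_{\bar b}(z)E_a(z)=E'_{\bar b}(z),
\end{align*}
where the last equality uses \eqref{eq:same}.
\end{proof}


\end{document}
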